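\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{asss}[theo]{Assumptions}
\setenumerate[1]{label=(\arabic*)}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\ }
\newcommand{\uend}{\hfill$\lrcorner$}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Isomorphism Testing in Time Quasipolynomial\\ in the Clique Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Isomorphism of $n$-vertex graphs of clique width $k$ can be decided in time
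$k^{O(\log k)}n^{O(1)}$. For graphs of rank width $k$, the same algorithm runs
in time $2^{O(k^2)}n^{O(1)}$. The algorithm is deterministic and needs no
decomposition as part of its input.
\end{abstract}

\section{Introduction}

Clique width \cite{CO} and rank width \cite{OS} are the standard analogues of
tree width for dense graphs. Both ask for a recursive partition of the vertex
set in which every cut has a simple adjacency matrix. For clique width the
matrix must have few distinct rows, and for rank width it must have small rank
over $\mathbb F_2$. The rank width of a graph is at most its clique width, and
the clique width is at most exponential in the rank width \cite{OS}.

Grohe and Schweitzer \cite{GS} proved that isomorphism of graphs of rank width
$k$ can be decided in time $n^{f(k)}$, for a non-elementary function $f$. They
asked for a running time of $n^{O(k)}$ and, beyond that, for fixed-parameter
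tractability. Grohe and Neuen \cite{GN} obtained the bound $n^{O(k)}$ by showing
that the Weisfeiler-Leman dimension of these graphs is at most $3k+4$, and
Kalampakas \cite{Kal} recently lowered the dimension to $3k+1$. For tree width
$k$ there are two incomparable bounds. The fixed-parameter algorithm of
\cite{LPPS} was improved to $2^{k\operatorname{polylog}k}n^{O(1)}$ in
\cite{GNSW}, and Wiebking \cite{Wie} extended Babai's quasipolynomial algorithm
\cite{Bab} to a running time of $n^{\operatorname{polylog}k}$.

We show that all isomorphisms between two $n$-vertex graphs can be computed in
time
\[
k^{O(\log k)}\,n^{O(1)}\ \text{ for clique width }k,\qquad
2^{O(k^2)}\,n^{O(1)}\ \text{ for rank width }k
\]
(Theorem~\ref{theo:main}). Thus the problem is fixed-parameter tractable, and it
stays in polynomial time up to clique width $2^{O(\sqrt{\log n})}$ and rank
width $O(\sqrt{\log n})$. The first bound carries over to graphs of tree width
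$k$ and to hypergraphs with $k$ vertices and $n$ edges
(Corollary~\ref{cor:tw}). For hypergraphs, Babai \cite{BabICM} asked for a
running time of this kind; compare Neuen's bound
$(k+n)^{\operatorname{polylog}k}$ \cite{Neu}. As clique width never exceeds $n$,
the exponent $\log k$ cannot be lowered to $(\log k)^{1-\eps}$ without beating
the best isomorphism test for general graphs that we know of \cite{HJ2}.

What we actually prove is a reduction, with these running times, to String
Isomorphism on a number of positions polynomial in the clique width. We then
apply the algorithm of Hajiaghayi and JafariRaviz \cite{HJ1}. Babai's algorithm
in its place gives $2^{\operatorname{polylog}k}n^{O(1)}$ for clique width $k$.
A bound of the same shape as ours, $d^{O(\log d)}n^{O(1)}$ for maximum degree
$d$, was recently obtained by Ye, Chu and Lin \cite{YCL}. We do not use their
result. We know it only through \cite{ADS,HJ2}, and its group theoretic part may
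overlap with ours.

The overall plan is that of \cite{GS}: decompose the graphs canonically, and
then compute cosets of isomorphisms from the leaves upwards. However, we do not
bound the width of the decomposition. At each node we describe the edges between
the parts by a family of complete bipartite graphs. The family may be large. We
only require that, once one part is fixed, it has a canonical colouring with
classes of size $k^{O(1)}$. Such a decomposition can be found in time polynomial
in both $n$ and $k$ (Theorem~\ref{theo:candec}). The main observation is that
submodular minimisation turns any function that correlates with a cut of small
rank into a canonical cut of small rank. If no small canonical family of
functions has this property, then either the graph falls apart after a flip, or
it looks like a ring. Flips are also central in \cite{GN}. The role of rings
recalls the theorem of DeVos and Mohar \cite{DM} on small separations in vertex
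transitive graphs, and the use of small colour classes recalls \cite{GNW}.

It remains to compare two sets of $m$ cosets in a group whose orbits have size
at most $s$. We do this in time $s^{O(\log s)}$ times a polynomial
(Theorem~\ref{theo:sets}). The recursion extends those of Luks \cite{Luk},
Miller \cite{Mil}, and Schweitzer and Wiebking \cite{SW}. Large alternating
groups are the obstacle, and we handle them with the rank argument behind the
Ray-Chaudhuri--Wilson inequality \cite{RW}. Two further devices, the case
distinction on a chief factor and the use of polynomially many recursive calls
on instances whose size is a fixed root of the original, appear in a quantum
algorithm for bounded degree in \cite{ADS}.

Section~\ref{sec:prel} collects the combinatorial background.
Sections~\ref{sec:rings}--\ref{sec:dec} construct the decomposition.
Sections~\ref{sec:obj}--\ref{sec:sets} contain the group theory and can be read
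independently. Section~\ref{sec:iso} combines the two parts.

We call a construction \emph{canonical} if every isomorphism between two inputs
carries the first output to the second. Logarithms are to base $2$, and all
constants hidden by $O(\cdot)$ are absolute.

\section{Cut Rank, Hierarchies, and Coherent Functions}\label{sec:prel}

Let $G$ be a graph with vertex set $V$. The \emph{cut rank} $\rho(X)$ of
$X\subseteq V$ is the rank over $\mathbb F_2$ of the adjacency matrix between
$X$ and $V\setminus X$. The function $\rho$ is symmetric and submodular
\cite{OS}. We call $X$ \emph{trivial} if it is $\emptyset$ or $V$.

The \emph{types} of $X$ are the classes of vertices of $X$ that have the same
neighbours outside $X$. In a rooted binary tree with leaf set $V$, the set of
leaves below a node is a \emph{branch}. The tree is a \emph{$k$-hierarchy} of $G$
if every branch has at most $k$ types (this is the module width of \cite{Rao}).
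A graph of clique width at most $k$ has a $k$-hierarchy, given by the parse tree
of a $k$-expression. A graph of rank width at most $k$ has a $2^k$-hierarchy.
Induced subgraphs inherit $k$-hierarchies, and every branch $X$ satisfies
$\rho(X)\le k$. We always assume $k\ge2$. Hierarchies are used only in the
analysis.

\begin{lem}\label{lem:sub}
\begin{enumerate}
\item For $w\colon V\to\mathbb Q$, the function $Y\mapsto\rho(Y)+w(Y)$ has a
unique inclusionwise minimal minimiser $Y(w)$, which can be computed in
polynomial time. If $w\ge w'$, then $Y(w)\subseteq Y(w')$.
\item If $p\colon V\to[0,1]$ is an average of indicator functions of sets of cut
rank at most $\lambda$, then $\int_0^1\rho(\{x\mid p(x)>t\})\,dt\le\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
For the algorithm see \cite{Sch}. The monotonicity is due to Topkis \cite{Top}.
Let $g=\rho+w$ and $g'=\rho+w'$, and let $Y,Y'$ be minimisers of $g,g'$. Then
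$g(Y\cap Y')+g'(Y\cup Y')\le g(Y)+g'(Y')$, so $Y\cap Y'$ minimises $g$. This
gives both uniqueness and monotonicity. Assertion (2) is the convexity of the
Lov\'asz extension \cite{Lov}.
\end{proof}

\subsection{Coherent Functions}

The 2-dimensional Weisfeiler-Leman algorithm computes in polynomial time a
partition of $V^2$ into canonically numbered \emph{colours} (see \cite{CP}). We
call a function or relation on $V^2$ \emph{coherent} if it is constant on every
colour. The identity and the adjacency matrix are coherent, and coherent
matrices are closed under transposition, products and entrywise operations.
Hence transitive closures of coherent relations are coherent, and so are
shortest path distances for coherent edge lengths. A partition is coherent if
its equivalence relation is.

The colours on the diagonal partition $V$ into \emph{fibres}. Every colour is a
biregular relation between two fibres. Thus, for a coherent $f$ and fibres
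$C,C'$, the distribution of $f(u,\cdot)$ on $C'$ is the same for all $u\in C$.
We refer to this fact as \emph{homogeneity}. For example, those parts of a
coherent partition that meet $C$ all meet it in the same number of vertices.

We write $\mu_Z$ for the uniform probability measure on a nonempty set $Z$. For
a fibre $C$, the \emph{Hamming distance}
\[
h_C(u,u'):=\mu_C\big(N(u)\mathbin\triangle N(u')\big)
\]
is a coherent pseudometric on $V$, and so is $h:=\max_Ch_C$.

For $X\subseteq V$, let $d_X(u,v)$ be the fraction of the pairs in the colour of
$(u,v)$ that have exactly one entry in $X$. For a probability measure $\nu$ and
a function $f$, let $\Cov_\nu(f,X)$ be the covariance of $f$ with the indicator
function of $X$. We abbreviate $\Cov_{\mu_C}$ to $\Cov_C$.

\begin{lem}\label{lem:dx}
\begin{enumerate}
\item $d_X$ is a pseudometric.
\item Let $C$ be a fibre with $1/4\le\mu_C(X)\le3/4$. Let
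$f\colon C^2\to[0,1]$ be coherent with mean $\bar f$, and suppose that
$d_X(u,x)\le1/8$ whenever $f(u,x)>0$. Then
$|\Cov_C(f(u,\cdot),X)|\ge\bar f/8$ for some $u\in C$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $u,v,w$, choose uniformly a triple whose three pairs have the same colours
as those of $(u,v,w)$. Each pair is then uniform in its colour. This gives the
triangle inequality.

For (2), let $a:=\mu_C(X)$ and $g:=1_X-a$. The mean of $g(u)g(x)$ over a colour
in $C^2$ is $a(1-a)-d_X(u,x)/2$, which is at least $1/8$ on the support of $f$.
So the mean of $g(u)\Cov_C(f(u,\cdot),X)$ over $u\in C$ is at least $\bar f/8$,
and $|g|\le1$.
\end{proof}

In a pseudometric space, a \emph{$\delta$-chain} is a sequence in which
consecutive points have distance at most $\delta$. The \emph{$\delta$-components}
are the classes of points joined by $\delta$-chains.

\begin{lem}\label{lem:chain}
Let $\delta>0$. A $\delta$-chain whose ends have distance $L$ contains at least
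$L/(4\delta)$ points whose closed balls of radius $\delta$ are mutually disjoint.
\end{lem}

\begin{proof}
For each integer $0\le i\le L/(4\delta)$, take the first point whose distance
from the start is at least $4\delta i$. This distance is less than
$4\delta i+\delta$.
\end{proof}

\section{Rings}\label{sec:rings}

The \emph{atoms} of a family $(Y_i)_{i\in I}$ of subsets of $V$ are the classes
of vertices that lie in the same sets $Y_i$. An \emph{$s$-cut system} is such a
family with $\rho(Y_i)\le s$ for all $i$ and with at least two atoms, together
with, for every atom $Z$, a colouring $\chi_Z$ of $I$ whose classes have size at
most $s$.

We obtain cut systems from triples $(R,\nu,(f_v)_{v\in V(R)})$, where $R$ is a
graph, $\nu$ is a rational probability measure on $V$, and the
$f_v\colon V\to[0,1]$ have rational values. Let $m:=|V(R)|$ and let $K$ be a
positive integer. The triple is a \emph{$K$-ring} if it satisfies the following
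conditions.
\begin{enumerate}[label=(R.\arabic*)]
\item\label{r1} For every $i$, all vertices of $R$ have the same number of
vertices at distance $i$. Some finite distance $L$ in $R$ satisfies
$L+1\ge m/K$.
\item\label{r2} $\|f_v-f_{v'}\|_\infty\le K/m$ for all edges $vv'$ of $R$.
\item\label{r3} $|\Cov_\nu(f_{v},X)|\ge1/K$ for some $v$ and some $X$ with
$\rho(X)\le k$.
\end{enumerate}
The first two conditions always hold if $m\le K$ and $R$ has no edges.

\begin{lem}\label{lem:ring}
There is a canonical polynomial time algorithm that, given $G,k,K$ and a triple
as above, either fails or returns a $(128kK^5)$-cut system. It does not fail if
the triple is a $K$-ring.
\end{lem}

\begin{proof}
We can check whether an output is a cut system, so it suffices to describe the
construction for a $K$-ring.

By \ref{r1}, every vertex starts a shortest path of length $L$. Hence $R$ has at
most $K$ components. Along such a path there are at least $(L+1)/(2j+1)$
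disjoint balls of radius $j$, so every ball of radius $j$ has at most $K(2j+1)$
vertices. Let $n_i$ be the size of a sphere of radius $i$. Then fewer than half
of the $i\in\{0,\dots,j\}$ have $n_i>4K$. Thus for a suitable $i$,
\begin{equation}\label{eq:sphere}
n_j\le n_i\,n_{j-i}\le16K^2 .
\end{equation}

Let $\lambda:=4kK$. For $t\in[0,1]$, let $Y_v(t)$ be the minimal minimiser of
\[
Y\mapsto\rho(Y)+\lambda\sum_{x\in Y}\nu(x)\big(t-f_v(x)\big).
\]
Comparison with $\emptyset$ shows $\rho(Y_v(t))\le\lambda$. Let $\bar f_v$ be the
mean of $f_v$ under $\nu$. Take $v_0,X$ from \ref{r3}. After complementing $X$
if necessary, the covariance is positive. It is at most
$\min\{\bar f_{v_0},1-\bar f_{v_0}\}$, so the interval
$J:=\{t\mid|t-\bar f_{v_0}|\le1/(2K)\}$ lies in $[0,1]$. For $v=v_0$ and
$t\in J$, the value of $X$ minus the smaller of the values of $\emptyset$ and
$V$ is at most
\[
k+\lambda\big(|t-\bar f_{v_0}|-1/K\big)<0 .
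\]
Hence $Y_{v_0}(t)$ is nontrivial for all $t\in J$. If $m<4K^2$, we return the
family $(Y_v(\bar f_v))_{v}$ with constant colourings.

Suppose that $m\ge4K^2$. Let $\theta:=1/(8K^2)$ and
$\ell:=\lfloor m/(4K^2)\rfloor\ge\theta m$. For integers $0\le j\le m/K$, let
$Y_{v,j}:=Y_v(jK/m)$. By \ref{r2} and Lemma~\ref{lem:sub}(1),
\begin{equation}\label{eq:mono}
Y_{v,j+i}\subseteq Y_{v',j}\quad\text{whenever }\dist_R(v,v')\le i .
\end{equation}
As $J$ has length $1/K$, there is a $j_0$ such that $Y_{v_0,j}$ is nontrivial
for $j_0\le j\le j_0+3\ell$.

For a component $T$ of $R$, let $p_{T,j}(x)$ be the fraction of the $v\in T$
with $x\in Y_{v,j}$. Consider the triples $(T,j,c)$ such that $c$ is a value of
$p_{T,j}$ and the set $\{x\mid p_{T,j}(x)>c\}$ is nontrivial and has cut rank at
most $\lambda/\theta$. If there are any, we return the family of these sets. We
colour $(T,j,c)$ by $(j,c)$, so the classes have size at most $K$.

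Otherwise, by Lemma~\ref{lem:sub}(2), any two values of a function $p_{T,j}$
differ by less than $\theta$. Let $g_x(v)$ be the number of $j$ with
$x\in Y_{v,j}$. Call a component $T$ \emph{good} if for every $x\in V$ the
function $g_x$ takes more than $\ell$ values on $T$.

\step{Claim 1.} The component $T$ of $v_0$ is good.

\step{Proof.} At least a fraction $\theta$ of $T$ has distance at most $\ell$
from $v_0$. By \eqref{eq:mono}, we have $p_{T,j_0+2\ell}\ge\theta$ on
$Y_{v_0,j_0+3\ell}$ and $p_{T,j_0+\ell}\le1-\theta$ outside $Y_{v_0,j_0}$. Hence
$p_{T,j_0+2\ell}>0$ and $p_{T,j_0+\ell}<1$ everywhere. So on $T$, every $g_x$
takes a value greater than $j_0+2\ell$ and a value at most $j_0+\ell$. By
\eqref{eq:mono}, it changes by at most $1$ along an edge.\uend

\medskip
We return the family of all $Y_{v,j}$ with $v$ in a good component. For a good
$T$, the restriction of $g_x$ to $T$ depends only on the atom $Z$ of $x$. Let
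$B_{Z,T}$ be the smallest nonempty set of the form $\{v\in T\mid g_x(v)=c\}$,
with ties broken by the least $c$. It has at most $m/\ell\le8K^2$ elements. For
$v\in T$, let $\chi_Z(v,j):=(j,\dist_R(v,B_{Z,T}))$. By \eqref{eq:sphere}, the
colour classes have size at most $K\cdot8K^2\cdot16K^2$.
\end{proof}

\section{Finding a Ring}\label{sec:find}

A \emph{$k$-flip} of $G$ is obtained by partitioning $V$ into at most $k$ sets
and complementing the adjacencies between some pairs of these sets, not
necessarily distinct. We regard the partition and the pairs as part of the flip.
This section proves the following lemma.

\begin{lem}\label{lem:find}
There are an $s=k^{O(1)}$ and a canonical polynomial time algorithm that, given
$k$ and a graph that has at least two vertices and a $k$-hierarchy, computes an
$s$-cut system or a disconnected $k$-flip.
\end{lem}

\subsection{Assumptions}

We fix numbers
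\[
1/k\gg\eps\gg\alpha\gg\tau\gg\sigma\gg1/K,
\]
each a sufficiently high constant power of its predecessor. By
Lemma~\ref{lem:ring}, it suffices to find a $K$-ring or a disconnected flip.
Whenever the algorithm has a choice between fibres, it follows their canonical
numbering. Functions defined on a fibre are extended to $V$ by $0$.

To \emph{test} a triple means to apply Lemma~\ref{lem:ring} and to stop if we
obtain a cut system. First, for all distinct fibres $C,C'$, we test the single
function $1_C$ with the measure $(\mu_C+\mu_{C'})/2$. Its covariance with $X$ is
$(\mu_C(X)-\mu_{C'}(X))/4$.

Call a coherent partition $S$ of a fibre $C$ \emph{coarse} if $|S|\le\tau^{-2}$.
Whenever a coarse partition appears below, we test the family $(1_Z)_{Z\in S}$
with the measure $\mu_C$ and the edgeless graph on $S$. Here the covariances are
$(\mu_Z(X)-\mu_C(X))/|S|$. Only polynomially many partitions appear, and all are
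computed canonically. If the tests fail, then these triples violate \ref{r3}.
So we may assume the following.

\begin{asss}\label{ass}
Let $\rho(X)\le k$.
\begin{enumerate}
\item $|\mu_C(X)-\mu_{C'}(X)|\le\tau/16$ for all fibres $C,C'$.
\item $|\mu_Z(X)-\mu_C(X)|\le\tau/16$ for every part $Z$ of every coarse
partition of a fibre $C$ that appears below.
\end{enumerate}
\end{asss}

Every fibre $C$ has more than $\tau^{-2}$ vertices. Otherwise a singleton
$X\subseteq C$ would violate (1) if $|C|=1$, and it would violate (2) for the
partition into singletons if $|C|>1$.

Let $X_0$ and $X_1$ be minimal branches whose measure in the first fibre is at
least $\tau/4$ and $1/3$, respectively. These measures are less than $\tau/2$
and $2/3$. Hence for every $Z$ that is a fibre or a part as in (2),
\begin{equation}\label{eq:x0}
\tau/8\le\mu_Z(X_0)\le\tau\qquad\text{and}\qquad1/4\le\mu_Z(X_1)\le3/4 .
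\end{equation}
In particular, every type of $X_0$ has $h$-diameter at most $\tau$. Let
$d:=d_{X_1}$. Two random vertices of $Z$ are separated by $X_1$ with probability
at least $3/8$. Thus for every partition as in (2),
\begin{equation}\label{eq:far}
d(u,u')\ge3/8\quad\text{for some $u,u'$ in a common part.}
\end{equation}

\subsection{Rings from a Pair of Fibres}

Let $G^*$ be a graph on $V$ with a coherent edge relation, in which every branch
has at most $k^2$ types. Let $h^*_C$ denote its Hamming distances. Let $C,C'$ be
fibres, possibly equal, and let $\theta>0$. Join $u,u'\in C$ by an edge of length
$h^*_{C'}(u,u')$ whenever this number is less than $\theta$, and let $D$ be the
resulting shortest path distance on $C$. Define $D'$ on $C'$ from $h^*_C$ in the
same way. We call $D,D'$ the \emph{path metrics} of $(G^*,C,C',\theta)$. They are
coherent and may take the value $\infty$. They are at least the Hamming
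distances, with equality where the latter are less than $\theta$.

For $0<r\le1$, we call $D$ \emph{$r$-aligned} if it takes a finite value of at
least $\sigma$, and the function $f(u,x):=\max\{0,r-D(u,x)\}$ satisfies
$|\Cov_C(f(u,\cdot),X)|\ge2\sigma$ for some $u\in C$ and some branch $X$.

\begin{lem}\label{lem:pair}
Given $r$ and path metrics $D,D'$ that are both $r$-aligned, we can canonically
compute a $K$-ring in polynomial time.
\end{lem}

\begin{proof}
Let $\delta$ be minimum such that some $\delta$-component of $(C,D)$ has diameter
at least $\sigma$. Then $0<\delta<\theta$ and $\delta\le1$. Let $\beta$ be the
measure in $C$ of an open ball of radius $\delta$; by homogeneity it does not
depend on the centre. Define $\delta',\beta'$ for $D'$ in the same way, and let
$K_0:=16k^4/\sigma$.

\step{Claim 1.} $\beta\ge\delta/K_0$ or $\beta'\ge\delta'/K_0$.

\step{Proof.} By symmetry, let $\delta'\le\delta$. We may assume that
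$\eta:=2k^2\beta$ is less than $\delta$. Let $X$ be a minimal branch with
$\mu_C(X)>k^2\beta$ or $\mu_{C'}(X)\ge\delta/2$. Then $\mu_C(X)\le\eta$; if $X$
is a leaf, this holds because $\beta\ge1/|C|$. If $\mu_{C'}(X)<\delta/2$, then
every type of $X$ meets $C$ in a set of diameter less than $\delta$. This gives
$\mu_C(X)\le k^2\beta$, a contradiction. So $\mu_{C'}(X)\ge\delta/2$, and some
type of $X$ meets $C'$ in a set of measure at least $\delta/(2k^2)$ and diameter
at most $\eta$. Hence every closed ball of radius $\eta$ in $C'$ has measure at
least $\delta/(2k^2)$.

If $\eta<\delta'$, it follows that $\beta'\ge\delta'/(2k^2)$. Otherwise, by
Lemma~\ref{lem:chain}, there are at least $\sigma/(4\eta)$ disjoint balls of this
kind. Then $\sigma\delta\le8k^2\eta$, that is, $\beta\ge\delta/K_0$.\uend

\medskip
If $\beta<\delta/K_0$, we exchange the roles of $C$ and $C'$. Let $S$ be the
partition of $C$ generated by the pairs at distance less than $\delta$, and let
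$m:=|S|$. Each part has measure $1/m$, and by the choice of $\delta$ it has
diameter less than $\sigma$. It contains the open ball of radius $\delta$ around
each of its points, so $\delta\le K_0/m$. By Lemma~\ref{lem:chain}, its diameter
$L$ satisfies $\beta L/(4\delta)\le1/m$, so $L\le4K_0/m$.

Let $R$ be the graph on $S$ in which two parts are adjacent if they contain
points at distance $\delta$. The union of two adjacent parts has diameter at
most $9K_0/m$. As some $\delta$-component has diameter at least $\sigma$, some
finite distance in $R$ is at least $\sigma m/(9K_0)$. With homogeneity, this
gives \ref{r1}. Let $\nu:=\mu_C$, and let $f_v$ be the average of $f(u,\cdot)$
over $u\in v$. Then \ref{r2} holds. So does \ref{r3}, because
$\|f_v-f(u,\cdot)\|_\infty\le\sigma$ for $u\in v$.
\end{proof}

\subsection{The Dense Case}

Suppose that there are fibres $C,C'$ such that both $(C,h_{C'})$ and $(C',h_C)$
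have a $\tau$-component of diameter at least $\alpha$. Let $D,D'$ be the path
metrics of $(G,C,C',2\tau)$. We show that $D$ is $2\tau$-aligned. The same then
holds for $D'$, and Lemma~\ref{lem:pair} yields a $K$-ring.

There is a $\tau$-chain whose ends have $D$-distance at least $\alpha$. By
Lemma~\ref{lem:chain}, balls of radius $2\tau$ have measure at most
$8\tau/\alpha$. By \eqref{eq:x0}, some type of $X_0$ meets $C$ in a set $U$ of
measure at least $\tau/(8k)$ and diameter at most $\tau$. For $u\in U$, the
function $f(u,\cdot)=\max\{0,2\tau-D(u,\cdot)\}$ is at least $\tau$ on $U$, and
its mean is at most $16\tau^2/\alpha$. Hence
\[
\Cov_C(f(u,\cdot),X_0)\ge\frac{\tau^2}{8k}-\frac{16\tau^3}{\alpha}\ge2\sigma .
\]

From now on, we assume that there is no such pair of fibres. Then $G$ is a flip
of a sparse graph.

\begin{lem}\label{lem:flip}
We can canonically compute a $k$-flip $F$ of $G$ with a coherent edge relation
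such that $\mu_C(N_F(u))\le\eps$ for all vertices $u$ and fibres $C$.
\end{lem}

\begin{proof}
Every fibre $C$ contains a set of measure at least $\tau/(8k)$ and $h$-diameter
at most $\tau$. So the $\tau$-components of $C$ form a coarse partition, for $h$
and for every $h_{C'}$. By \eqref{eq:x0}, all these components meet $X_0$. We
also use the following observation twice: if a space is covered by $k$ sets of
diameter at most $x$, then it has at most $k$ $x$-components, each of diameter
at most $2kx$.

\step{Claim 1.} For all fibres $C,C'$, the $\tau$-components of $(C,h_{C'})$
have diameter at most $12k\alpha$.

\step{Proof.} As we are not in the dense case, we may assume that the
$\tau$-components of $(C',h_C)$ have diameter less than $\alpha$. Grouping them
by a type of $X_0$ that they meet, we cover $C'$ by $k$ sets of diameter at most
$3\alpha$. Call the $3\alpha$-components of $(C',h_C)$ \emph{clusters}. They have
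diameter at most $6k\alpha$ and, by homogeneity, measure at least $1/k$.

Choose $y$ uniformly from $C'$ and $y'$ uniformly from the cluster of $y$. The
probability that $u\in C$ is adjacent to exactly one of $y,y'$ does not depend on
$u$, so it is at most $6k\alpha$. A cluster in which $N(u)$ has density $a$
contributes, in proportion to its measure, $2a(1-a)\ge\min\{a,1-a\}$. Hence
$N(u)\cap C'$ differs from a union of clusters in measure at most $6k\alpha$.
Distinct unions differ in measure at least $1/k>12k\alpha+\tau$. So the union
does not change along a $\tau$-chain.\uend

\medskip
Thus the $\tau$-components of $(C,h)$ have diameter at most $12k\alpha$, for
every fibre $C$. Grouping all of them by types of $X_0$, we cover $V$ by $k$ sets
of $h$-diameter at most $25k\alpha$. Let $\mathcal U$ be the set of
$25k\alpha$-components of $(V,h)$. It has at most $k$ members, each of diameter
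at most $50k^2\alpha$, and they meet every fibre in measure $0$ or at least
$1/k$. Let $\gamma:=50k^3\alpha$.

Let $U,U'\in\mathcal U$, and let $C,C'$ be fibres such that $P:=U\cap C$ and
$Q:=U'\cap C'$ are nonempty. Let $a$ be the edge density of $P\times Q$. For
$u,u'\in U$ we have $\mu_Q(N(u)\mathbin\triangle N(u'))\le\gamma$. Hence
$|\mu_Q(N(u))-a|\le\gamma$ for all $u\in U$. Symmetrically, $a_y:=\mu_P(N(y))$
satisfies $|a_y-a|\le\gamma$ for all $y\in U'$. Averaging over $u,u'\in P$ shows
that the mean of $2a_y(1-a_y)$ over $y\in Q$ is at most $\gamma$. Therefore $a$
is within $2\gamma$ of $0$ or $1$.

Changing one of $C,C'$ changes $a$ by at most $\gamma$. So the nearest integer
depends only on $U$ and $U'$. We complement the pairs $U,U'$ for which it is
$1$. The resulting graph $F$ is coherent, and $\mu_Q(N_F(u))\le3\gamma\le\eps$
for all $u$ and all sets $Q$ as above.
\end{proof}

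\subsection{The Sparse Case}

If $F$ is disconnected, we return it. So suppose that $F$ is connected. Every
branch has at most $k^2$ types in $F$. For fibres $C,C'$, the \emph{block}
$F[C,C']$ is the bipartite graph on disjoint copies of $C$ and $C'$ with the
adjacencies of $F$. We call it \emph{nonempty} if it has an edge. A nonempty
block is biregular, so its components induce coherent partitions of both $C$ and
$C'$.

\step{Case 1: Some nonempty block $F[C,C']$ has at most $1/\eps$ components.}

Let $p\le\eps$ be its density, and let $D,D'$ be the path metrics of
$(F,C,C',2p)$. Note that two vertices of $C$ have Hamming distance less than
$2p$ exactly if they have a common neighbour in $C'$. We show that $D$ is
$r$-aligned for $r:=1/(64k^2)$. By symmetry so is $D'$, and
Lemma~\ref{lem:pair} applies.

The vertices of $C'\setminus X_1$ with a neighbour in $C\cap X_1$ have measure at
most $k^2p$, and the same holds with $C,C'$ exchanged. As colours are biregular,
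every edge of the block has $d$-length at most $2k^2p$. So $d(u,u')\le4k^2p$
whenever $D(u,u')<2p$. Along a shortest path for $D$, we alternately traverse a
maximal segment of length less than $2p$ and one further edge. This takes at
most $D(u,u')/p+1$ moves, so
\begin{equation}\label{eq:lip}
d(u,u')\le4k^2\big(D(u,u')+p\big).
\end{equation}

By \eqref{eq:far}, there is a shortest path $u_0y_0u_1y_1\dots u_L$ in the block
with $u_i\in C$ and $d(u_0,u_L)\ge3/8$. Then $\sigma\le D(u_0,u_L)<\infty$ and
$L\ge3/(32k^2p)\ge r/p$. The neighbourhoods of $y_0,y_2,y_4,\dots$ in $C$ are
disjoint and have measure $p$. That of $y_{2i}$ lies within $D$-distance
$2p(2i+1)$ of $u_0$. So balls of radius $r/2$ have measure at least
$p\lfloor r/(8p)\rfloor\ge r/16$, and $f:=\max\{0,r-D\}$ has mean at least
$r^2/32$. By \eqref{eq:lip}, we have $d\le1/8$ on the support of $f$.
Lemma~\ref{lem:dx}(2) gives a covariance of absolute value at least
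$r^2/256\ge2\sigma$.

\step{Case 2: Every nonempty block has more than $1/\eps$ components.}

Let $C_1,C_2,\dots$ be the fibres. Starting from the edgeless graph, we add the
edges of $F$ between $C_i$ and $C_j$, for $j\le i$, in the lexicographic order of
$(i,j)$. At every stage the edge relation is the restriction of that of $F$ to a
set of the form $(Z\times Z)\cup(C_i\times W)\cup(W\times C_i)$. Within each of
the three products, the edges that leave $X_1$ from a fixed type form a complete
bipartite graph. So at every stage $X_1$ splits at most $3k^2$ components. The
same bound holds for a single block.

Let $F'$ be the first stage whose components divide some fibre into at most
$1/\eps$ parts. Let $F''$ be the previous stage and $F[C,C']$ the block added to
it. The partition of that fibre has just changed, so the fibre is joined to $C$
and $C'$ by paths in $F'$. By homogeneity, the same components of $F'$ meet all
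three fibres. So $F'$ divides $C$ and $C'$ into at most $1/\eps$ parts.

Now consider the partitions of $C$ and of $C'$ by the components of $F''$, and by
the components of the block. Let $S$ be the first of these four with the fewest
parts; by symmetry, suppose that it partitions $C$. Then $m:=|S|>1/\eps$. If two
vertices of $C\cup C'$ lie in a common component of $F''$ or of the block, then
their $d$-distance is at most $3k^2/m$.

Let $R$ be the graph on $S$ in which two parts are adjacent if they are joined by
a walk in $F'$ that uses at most two edges of the block. Every vertex of $C'$ has
a neighbour in $C$. Hence the components of $R$ correspond to those of $F'$ on
$C$. Each edge of $R$ accounts for at most five of the short $d$-distances above,
and each part for one more. Writing $[u]$ for the part of $u$, we get
\[
d(u,x)\le18k^2\big(\dist_R([u],[x])+1\big)/m .
\]
By \eqref{eq:far}, applied to the components of $F'$ on $C$, some finite distance
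$L$ in $R$ satisfies $L+1\ge m/(48k^2)$. With homogeneity, this gives \ref{r1}.

Let $r:=1/(200k^2)$, $\nu:=\mu_C$, and $f_v(x):=\max\{0,r-\dist_R(v,[x])/m\}$.
Then \ref{r2} holds. The coherent function $f_{[u]}(x)$ has mean at least
$r^2/4$, because balls of radius $rm/2$ in $R$ have at least $rm/2$ vertices. On
its support, $d\le18k^2(r+\eps)\le1/8$. So \ref{r3} follows from
Lemma~\ref{lem:dx}(2). This completes the proof of Lemma~\ref{lem:find}.\qed

\section{Constructing Canonical Decompositions}\label{sec:dec}

A \emph{rectangle} is a pair $(A,B)$ of vertex sets. It \emph{covers} $xy$ if
$(x,y)$ or $(y,x)$ lies in $A\times B$. A matrix of small rank may have
exponentially many distinct rows and columns. In a graph with a $k$-hierarchy, it
nevertheless has a description with small colour classes.

\begin{lem}\label{lem:rect}
Let $G$ have a $k$-hierarchy, and let $\rho(Y)\le s$ with $s\ge1$. Given $G$ and
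$Y$, we can canonically compute in polynomial time a coloured family of
rectangles that cover exactly the edges between $Y$ and $V\setminus Y$, with at
most $2ks$ rectangles of each colour.
\end{lem}

\begin{proof}
Apply the Weisfeiler-Leman algorithm to $G$ with the set $Y$ marked. Let
$C\subseteq Y$ and $C'\subseteq V\setminus Y$ be fibres. Suppose that the
adjacency matrix between them has $a$ distinct rows and $b$ distinct columns. If
$a\le b$, we cover its edges with one rectangle for each class of equal rows, and
otherwise with one for each class of equal columns. We colour these rectangles by
the numbers of $C$ and $C'$. It remains to prove $\min\{a,b\}\le2ks$.

Suppose that $a,b>k$. Choose sets $A,B$ of representatives of the distinct rows
and columns. Let $X$ be a minimal branch that contains more than $k$ elements of
$A$ or more than $k$ elements of $B$, say of $A$. It contains at most $2k$
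elements of $B$. Two elements $u,u'$ of $A\cap X$ have the same type. The classes
of equal columns all have the same size, so the rows of $u$ and $u'$ differ in a
nonzero fraction of $C'$ that is at most $2k/b$.

The same holds for all pairs in the colour of $(u,u')$, and by homogeneity every
column distinguishes some such pair. So we can choose at least $b/(2k)$ of these
pairs, each differing in a column in which none of the earlier ones differs.
Their differences are linearly independent. Hence $b/(2k)\le s$.
\end{proof}

An \emph{$s$-decomposition} of $G$ consists of a rooted tree, a set
$\gamma(t)\subseteq V$ for every node $t$, a family $(A_i,B_i)_{i\in I_t}$ of
rectangles in $\gamma(t)$ for every inner node $t$, and a colouring $\chi_u$ of
$I_t$ for every child $u$ of $t$, subject to the following conditions.
\begin{enumerate}[label=(D.\arabic*)]
\item $\gamma(t)=V$ at the root, and $|\gamma(t)|=1$ at the leaves. For every
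inner node $t$, the sets $\gamma(u)$ of its children partition $\gamma(t)$ into
at least two parts.
\item\label{d2} Two vertices in distinct parts of $\gamma(t)$ are adjacent if and
only if they are covered by $(A_i,B_i)$ for some $i\in I_t$.
\item The classes of every $\chi_u$ have size at most $s$.
\end{enumerate}

\begin{theo}[Canonical Decomposition Theorem]\label{theo:candec}
There is a canonical algorithm that, given $k$ and an $n$-vertex graph that has a
$k$-hierarchy, computes a $k^{O(1)}$-decomposition in time $(n+k)^{O(1)}$.
\end{theo}

\begin{proof}
Starting at the root, we apply Lemma~\ref{lem:find} to $G[\gamma(t)]$ whenever
$|\gamma(t)|\ge2$. If we get a disconnected flip, its components are the parts.
The complemented pairs of sets are the rectangles, and all have the same colour.
If we get a cut system, its atoms are the parts. We take the rectangles of
Lemma~\ref{lem:rect} for all sets $Y_i$ of the system. For the child with atom
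$Z$, a rectangle belonging to $Y_i$ is coloured by the pair consisting of
$\chi_Z(i)$ and its colour from Lemma~\ref{lem:rect}. The tree has fewer than
$2n$ nodes.
\end{proof}

\section{Computing with Objects}\label{sec:obj}

Groups act from the right and are given by generators, and cosets are given by a
representative and a group. The empty set counts as a coset. We freely use the
polynomial time algorithms for orbits, block systems, pointwise stabilisers,
kernels and preimages, intersections with normal subgroups, and chief series
\cite{KL,Ser}. If a union of given cosets is known to be a coset, it can be
computed in polynomial time. We write $\Gamma_{(A)}$ for the pointwise stabiliser
of $A$, and $\Gamma^A$ for the group induced on an invariant set $A$.

An \emph{object} for a group $\Gamma$ is an element of a set on which $\Gamma$
acts. Tuples and sets of objects are again objects. To \emph{compare} two objects
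$x,y$ means to compute the coset
\[
\Iso_\Gamma(x,y):=\{g\in\Gamma\mid x^g=y\}.
\]
\emph{String Isomorphism} is the problem of comparing two colourings, called
\emph{strings}, of the domain of a permutation group.

\begin{theo}\label{theo:si}
String Isomorphism on $N$ positions can be solved in time
$2^{\operatorname{polylog}N}$ \textup{\cite{Bab}}, and in fact in time
$N^{O(\log N)}$ \textup{(\cite[Proposition~7.2]{HJ1}; see also
\cite[Section~1]{HJ2})}.
\end{theo}

In this and the next two sections, we fix $s\ge2$ and a group
$\Gamma\le\Sym(\Omega)$ whose orbits have size at most $s$. All algorithms have
an oracle for String Isomorphism on $s^{O(1)}$ positions.

With this oracle, we can intersect cosets $\Lambda_1,\Lambda_2$ of two groups
with orbits of size $s^{O(1)}$ in polynomial time. Indeed, we need the elements
of $\Lambda_1\times\Lambda_2$ that preserve the diagonal of the squared domain,
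and we impose this condition on one orbit of the product group at a time.

We say that a list of objects is \emph{given} if all pairs in it have been
compared. By coset intersection, we can then also compare translates and tuples
of these objects, with respect to any subgroup of $\Gamma$.

\begin{lem}\label{lem:family}
Let $\Gamma$ act on a set $P$ of size $s^{O(1)}$. Given objects $x_i,y_i$ for
$i\in P$, we can compute
$\{g\in\Gamma\mid x_i^g=y_{i^g}\text{ for all }i\in P\}$ in polynomial time.
\end{lem}

\begin{proof}
Consider the permutations $(i,\omega)\mapsto(i^\pi,\omega^{g_i})$ of
$P\times\Omega$, where $\pi\in\Sym(P)$ and $g_i\in\Iso_\Gamma(x_i,y_{i^\pi})$.
They form a coset of a direct product of wreath products, which we read off from
the given comparisons. We intersect it with $\Gamma$, acting on $P\times\Omega$.
\end{proof}

A \emph{$\Gamma$-tree} is a rooted tree with an explicit action of $\Gamma$ by
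automorphisms. Let $v$ be an inner node with $b$ children, and let $\Gamma(v)$ be
the group that its stabiliser induces on them. We call $v$ \emph{narrow} if
$b\le s^{12}$ and $\log^2(2b)\le\log(2b|\Gamma(v)|)$, and \emph{wide} otherwise.
The \emph{cost} of $v$ is $\log^2(2b)$ if it is narrow and $\log(2b|\Gamma(v)|)$
if it is wide. The cost of the tree is the largest total cost of a path from the
root to a leaf. A tree of cost $c$ has $2^{O(c)}$ nodes. When we pass to a
subgroup of $\Gamma$, we keep the classification of the nodes and their costs. A
\emph{string on the tree} is a colouring of its leaves.

\begin{lem}\label{lem:string}
Two strings on a $\Gamma$-tree of cost $c$ can be compared in time
$2^{O(c)}|\Omega|^{O(1)}$.
\end{lem}

\begin{proof}
Working upwards, we compare all objects that consist of a node and the part of
one of the two strings below it. For two such objects, we first translate one
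node to the other, if possible, and pass to its stabiliser. If the node $v$ is
narrow, we apply Lemma~\ref{lem:family} to its children. If it is wide, then for
each element of $\Gamma(v)$ we intersect the corresponding comparisons of the
children, and we take the union of the results.
\end{proof}

\section{Witnesses for Proper Subgroups}\label{sec:wit}

In this section we show that every proper subgroup of $\Gamma$ fixes a string, on
a tree of small cost, that $\Gamma$ does not fix. We use the following known
facts. The first and the last depend on the classification of finite simple
groups.

\begin{enumerate}[label=(G.\arabic*)]
\item\label{g1} Let a group $\Delta$ act transitively on a set $A$ of size
$w\ge2$. In polynomial time we can find one of the following:
\begin{enumerate}[label=(\alph*)]
\item an $a\ge2$ and a normal subgroup of index $a^{O(\log a)}$ whose orbits on
$A$ have size at most $w/a$;
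\item a normal subgroup $\Delta_1\ge\Delta_{(A)}$ of index at most $w$, an
epimorphism $\varphi\colon\Delta_1\to\Alt(q)$ with $q\ge8$, and a
$\Delta_1$-equivariant map from $A$ onto the $j$-element subsets of $[q]$, for
some $1\le j\le q/2$.
\end{enumerate}
This is the Cameron--Mar\'oti theorem in the form of \cite[Theorem~3.2.1]{Bab},
applied to a primitive action on $a$ blocks.

\item\label{g2} Let $q\ge5\log s+20$. A subgroup of $\Alt(q)$ of index at most
$s$ lies between the pointwise and the setwise stabiliser of a unique set of size
at most $\log s$ \cite[Theorem~5.2A]{DixM}.

\item\label{g3} Let $\Delta\le\Sym(A)$ and let $\varphi\colon\Delta\to\Alt(q)$ be
an epimorphism with $q>\max\{8,2+\log|A|\}$. Let $U$ be the set of points whose
stabiliser is mapped onto $\Alt(q)$. Then $\Delta_{(U)}$ is mapped onto
$\Alt(q)$. This is Babai's Unaffected Stabilisers Lemma \cite{Bab}.

\item\label{g4} Every finite simple group is generated by two elements, and every
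$6$-transitive subgroup of $\Sym(q)$ contains $\Alt(q)$.
\end{enumerate}

A \emph{module} of a group $\Delta$ is a nontrivial elementary abelian quotient
$N/M$ of two normal subgroups. We view it as a vector space on which $\Delta$
acts by conjugation. In a descending chain of subgroups, we allow two kinds of
steps. A step to a normal subgroup of index $b$ has \emph{price} $\log b$. A step
to an arbitrary subgroup of index $b\le s$ has price $\log^2b$.

\begin{lem}\label{lem:hyper}
Let $\Delta$ be a permutation group with orbits of size at most $w\le s$, and let
$E=N/M$ be a module of $\Delta$. In polynomial time we can compute a hyperplane
of $E$ and a chain of total price $O(\log s\cdot\log w)$ from $\Delta$ to a
subgroup that stabilises this hyperplane.
\end{lem}

\begin{proof}
We may always replace $E$ by a nonzero quotient, since hyperplanes pull back. We
use two reductions.

\emph{Descending to a normal subgroup $\Psi$.} If $(N\cap\Psi)M\ne N$, then
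$\Psi$ acts trivially on the nonzero quotient $N/(N\cap\Psi)M$, and the chain can
end at $\Psi$. Otherwise $E\cong(N\cap\Psi)/(M\cap\Psi)$ is a module of $\Psi$.

\emph{Restricting to an orbit.} Let $A_1,A_2,\dots$ be the orbits, and let
$N_i:=N_{(A_1\cup\dots\cup A_i)}$. Take the least $i$ with $N_iM\ne N$. Then
$N/N_iM\cong N_{i-1}/(N_{i-1}\cap N_iM)$ is a module of $\Delta^{A_i}$, because
$N_i$ is the kernel of $N_{i-1}$ on $A_i$. Chains in $\Delta^{A_i}$ lift to
$\Delta$ at the same price.

It suffices to reduce the orbit size by some factor $a\ge2$ at price
$O(\log s\cdot\log a)$. We restrict to an orbit and apply \ref{g1}. In case (a)
we descend to the normal subgroup. In case (b) we descend to $\Delta_1$, at price
at most $\log s$, and restrict to an orbit $A$ again. The map $\varphi$ factors
through the action on $A$. So we may assume that $\Delta\le\Sym(A)$ is
transitive, that $\varphi\colon\Delta\to\Alt(q)$ is onto, and that the point
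stabilisers have intransitive images. Let $\Psi:=\ker\varphi$. Its orbits have
size at most $w/q$. If $q<5\log s+20$, we descend to $\Psi$ at price
$O(\log s\cdot\log q)$.

Suppose that $q\ge5\log s+20$. For $x\in A$, let $T(x)\subseteq[q]$ be the set
that \ref{g2} assigns to $\varphi(\Delta_x)$. These sets have a common size $t$
with $1\le t\le\log s$. The sets $B_T:=\{x\mid T(x)=T\}$ are $\Psi$-invariant and
have size at most $w/\binom qt$. Since $\Alt(q)$ is simple and nonabelian,
$N\Psi=M\Psi$. Hence $N=(N\cap\Psi)M$, and $E$ is a module of $\Psi$.

For a $5$-element set $J\subseteq[q]$, let $\Delta(J)$ consist of the elements of
$\varphi^{-1}(\Alt(J))$ that fix pointwise every $B_T$ with $T\cap J=\emptyset$.

\step{Claim 1.} $\varphi(\Delta(J))=\Alt(J)$.

\step{Proof.} Let $T\cap J=\emptyset$. By \ref{g3}, applied to
$\varphi^{-1}(\Alt([q]\setminus T))$, the pointwise stabiliser of $B_T$ in this
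group is mapped onto $\Alt([q]\setminus T)$. So its pointwise stabiliser in
$\varphi^{-1}(\Alt(J))$ is a normal subgroup that is mapped onto $\Alt(J)$. The
intersection of two such normal subgroups contains their commutator. As $\Alt(J)$
is perfect, the intersection is mapped onto $\Alt(J)$ as well.\uend

\step{Claim 2.} If $J_1,\dots,J_{t+1}$ are disjoint and $g_i\in\Delta(J_i)$, then
$(g_1-1)\cdots(g_{t+1}-1)$ acts on $E$ as zero.

\step{Proof.} Let $x\in N\cap\Psi$. By induction on $i$, the iterated commutator
$[x,g_1,\dots,g_i]$ lies in $\Psi$ and fixes $B_T$ pointwise whenever $T$ misses
one of $J_1,\dots,J_i$. Indeed, if $T$ misses $J_i$, then $g_i$ is trivial on
$B_T$. Moreover, $g_i$ permutes the sets $B_T$ for which $T$ misses an earlier
$J_j$. For $i=t+1$, every $T$ misses one of the sets, so the commutator is
trivial.\uend

\medskip
Compose a nonzero linear form on $E$ with as many factors $g_i-1$ as possible,
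for disjoint sets $J_i$, such that the result is nonzero. By Claim~2 we use at
most $t$ factors. Let $Q\subseteq[q]$ have size $5t$ and contain the sets used.
The resulting form is invariant under
\[
\Xi:=\langle\Delta(J)\mid J\cap Q=\emptyset\rangle .
\]
Thus $E':=E/[E,\Xi]$ is nonzero. By conjugation this holds for every $Q$ of size
$5t$, so the algorithm may choose $Q$ arbitrarily.

The group $\Xi$ is normal in $\Delta':=\varphi^{-1}(\Alt([q]\setminus Q))$, and
$\Delta'=\Xi\Psi$ by Claim~1. We recursively compute a chain $(\Psi_i)$ for the
module $E'$ of $\Psi$. Then $(\Xi\Psi_i)$ is a chain from $\Delta'$ whose price is
no larger, and its last group stabilises the same hyperplane of $E'$.

We reach $\Delta'$ from $\Delta$ by fixing the points of $Q$ one at a time, at
price at most $5t\log^2q$. This is $O(\log s\cdot\log\binom qt)$, as required.
Indeed, if $t\le\sqrt q$, then $t\log q\le2\log\binom qt$ and $q\le s$. Otherwise
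$q\le\log^2s$, so $\log^2q=O(\log s)$, and $t\le\log\binom qt$.
\end{proof}

\begin{lem}\label{lem:wit}
Given a proper subgroup $\Theta<\Gamma$, we can compute in time
$s^{O(\log s)}|\Omega|^{O(1)}$ a $\Gamma$-tree of cost $O(\log^2s)$ and a string
on it that is fixed by $\Theta$ but not by $\Gamma$.
\end{lem}

\begin{proof}
Stabilise the orbits of $\Gamma$ pointwise one after the other, and refine the
resulting normal series to a chief series. It has consecutive terms $M<N$ with
$\Theta N=\Gamma\ne\Theta M$. We replace $\Theta$ by $\Theta M$. For some orbit
$A$ we have $N_{(A)}\le M$, so $N/M$ is a chief factor of $\Gamma^A$. The group
$S:=(\Theta\cap N)/M$ is a proper subgroup of $N/M$ and is normalised by
$\Theta$.

\step{Case 1: $E:=N/M$ is an elementary abelian $p$-group.}

Then $S$ is normalised by $\Theta N=\Gamma$ and hence trivial. So we can identify
the cosets of $\Theta$ with $E$. Now $\Gamma$ acts on $E$ by affine maps, $N$
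acts by translations, and $\Theta$ fixes $0$. Apply Lemma~\ref{lem:hyper} to $E$.
The cosets of the groups in the chain, with repeated groups omitted, form a
$\Gamma$-tree of cost $O(\log^2s)$. Its leaves are equivariantly labelled by
hyperplanes. Below each leaf we attach the $p\le s$ translates of its hyperplane,
and we mark the one that contains $0$. The marking is invariant under $\Theta$
but not under $N$.

\step{Case 2: $N/M=T_1\times\dots\times T_r$, for copies $T_i$ of a nonabelian
simple group $T$.}

Then $r\le s$, because $2^r$ divides $s!$. We can compute a faithful primitive
action of $T$ of degree at most $s$ \cite{Luk87}. By \ref{g1}, either
$|T|\le s^{O(\log s)}$, or we obtain an isomorphism $T\cong\Alt(q)$ with
$8\le q\le s$. In the first case, let $P_i$ be $T_i$ with the conjugation action.
In the second, let $P_i$ be the natural domain of $T_i$. In both cases
isomorphisms between the $T_i$ induce bijections between the $P_i$, so $\Gamma$
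acts on their disjoint union $P$.

We arrange $P^{12}$ as the leaves of a tree of height $2$, by grouping the tuples
according to the sets $P_i$ that contain their entries. The root has at most
$s^{12}$ children. Every other inner node $v$ has at most $s^{12}$ children, or it
has $|T|^{12}$ children and $|\Gamma(v)|\le|\Aut(T)|^{12}\le s^{O(\log s)}$. So
the cost is $O(\log^2s)$.

Suppose that $S\ne1$. We mark the pairs of $6$-tuples that lie in a common orbit
of $S$. The marking is $\Theta$-invariant. The $\Gamma$-conjugates of $S$ generate
$N/M$. So if the marking were $\Gamma$-invariant, then $S$ and $N/M$ would have
the same orbits on $P^6$. By \ref{g4}, $S$ would then project onto every $T_i$; for
the conjugation action, note that $T_i$ is regular on the orbit of a generating
tuple. By Scott's lemma \cite{Sco}, a proper subdirect product of nonabelian
simple groups links two coordinates $i,j$ by an isomorphism. Then $S$ preserves a
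bijection $P_i\to P_j$, which $N/M$ does not. This is a contradiction.

Suppose that $S=1$. Then $\Gamma/N\cong\Theta/M$, and through this quotient
$\Gamma$ acts on a second copy $P'$ of $P$. We arrange $P\times P'$ in a tree of
height $2$ as before and mark the diagonal. It is invariant under $\Theta$. It is
not invariant under $N$, which acts trivially on $P'$ but not on $P$.
\end{proof}

\section{Comparing Sets of Objects}\label{sec:sets}

Fix a $\Gamma$-tree. A \emph{tagged object} is a pair consisting of an object and
a string on the tree, its \emph{tag}.

\begin{lem}\label{lem:tag}
Let $X,X'$ be sets of at most $m$ given tagged objects, over a $\Gamma$-tree of
cost $c$, such that the tags within each set are distinct. Then $X$ and $X'$ can
be compared in time $2^{O(c)}(m+|\Omega|)^{O(1)}$.
\end{lem}

\begin{proof}
The \emph{trace} of a tagged object on a set of nodes is the string obtained from
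its tag by blanking all leaves that are not below these nodes. We describe a
recursive procedure with one more argument, the \emph{window} $A$. This is a set
of sibling nodes that is invariant under the current group $\Gamma$, such that
the traces on $A$ are distinct within $X$ and within $X'$. Initially $A$ consists
of the root.

We may assume that $|X|=|X'|=m\ge2$. Let $w:=|A|$. New tags are compared by
Lemma~\ref{lem:string}. To \emph{branch over} a subgroup means to solve the
problem in each of its cosets, by translating $X'$, and to unite the results.

\step{Step 1: Splitting the window.}
Suppose that $A$ is partitioned into invariant sets $A_1,\dots,A_r$. An
\emph{$i$-class} is a maximal subset of $X$ or of $X'$ with a common trace on
$A_1\cup\dots\cup A_i$. The $r$-classes are singletons. We view an $(i-1)$-class
as the set of its $i$-classes, tagged by their traces on $A_i$. For
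$i=r,\dots,2$, we compare the $(i-1)$-classes by recursive calls with window
$A_i$. What remains is a single instance with window $A_1$ and at most $m$
objects.

Calls are only needed for two classes with the same number $z$ of subclasses. If
there are $n_z$ such classes, then $\sum_zn_zz\le2m$. Hence for each $i$,
\begin{equation}\label{eq:split}
\sum_zn_z^2\,z^{20}\le4m^{20}.
\end{equation}

\step{Step 2: Windows of size one.}
Let $A=\{v\}$. If $v$ is a leaf, the traces determine which objects correspond,
and we intersect their comparisons. If $v$ is wide, we branch over the kernel of
the action on its children and apply Step~1 to the partition of the children into
singletons. If $v$ is narrow, we take its children as the new window. Thus in all
remaining cases $2\le w\le s^{12}$.

\step{Step 3: Intransitive groups and small quotients.}
If $\Gamma$ is intransitive on $A$, we apply Step~1 to the orbits, with $A_1$ a
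largest one, and \emph{restart} with the remaining instance. The other orbits
have size at most $w/2$. If $\Gamma$ is transitive, we apply \ref{g1}. In case
(a), we branch over the normal subgroup and apply Step~1 to its orbits.

In case (b), let $\Gamma_1$ be the normal subgroup. For $i\in[q]$, let $W_i$ be
the set of nodes of $A$ whose $j$-element set contains $i$. Inducing the action
on $[q]$ from $\Gamma_1$ to $\Gamma$, we get an action of $\Gamma^A$ on a disjoint
union $P$ of at most $w$ \emph{copies} of $[q]$, and an equivariant family
$(W_i)_{i\in P}$ of subsets of $A$. We have $|P|\le w^2$ and $|W_i|\le w/2$. The
group $\Gamma_1$ induces $\Alt(q)$ on each copy, and the sets $W_i$ of each copy
cover $A$. For $J\subseteq P$, let $W_J:=\bigcup_{i\in J}W_i$.

\step{Step 4: Agreement sets.}
Let $t\le q/2$ be the largest integer with $\binom qt\le m^2$. Call
$J\subseteq P$ \emph{short} if it lies in one copy and $|J|\le2t+2$. A short set
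is the union of two sets of size at most $t$ and at most two points. So there are
at most $w^{O(1)}m^4$ short sets.

The \emph{agreement set} of a pair $(x,y)\in X^2$ in a copy consists of those $i$
in the copy for which $x$ and $y$ have the same trace on $W_i$. For a nonempty
short $J$, let $c_X(J)$ list, for every $z$, the number of pairs that have an
agreement set of size $z$ containing $J$.

We compare $c_X$ with $c_{X'}$ as follows. With each short $J$ we associate the
object that consists of $c_X(J)$ and the family, indexed by $i\in P$, of the
objects of the short sets $J\cup\{i\}\ne J$. Undefined entries are blank. We do
the same for $X'$ and compare all these objects by Lemma~\ref{lem:family}, in
order of decreasing $|J|$. The objects of $J=\emptyset$ give
$\Iso_\Gamma(c_X,c_{X'})$, which contains $\Iso_\Gamma(X,X')$.

If this coset is empty, we stop. Otherwise we translate $X'$ so that
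$c_X=c_{X'}$, and we replace $\Gamma$ by the stabiliser of $c_X$. If $\Gamma^A$
has become smaller, we restart. So we may assume that $c_X=c_{X'}$ is
$\Gamma$-invariant. The next two claims then hold for both $X$ and $X'$.

\step{Claim 1.} Every agreement set has size at most $t$ or at least $q-t$.

\step{Proof.} Suppose that in some copy exactly $b\ge1$ pairs have an agreement
set of size $z$, where $t<z<q-t$. Then $t+1\le q/2$, so $\binom q{t+1}>m^2\ge b$.
Let $B$ be the inclusion matrix of the $(t+1)$-subsets of the copy against these
$b$ agreement sets, and let $B_0$ be their inclusion matrix against all
$z$-subsets. By invariance, the entry of $BB^{\mathsf T}$ at $(J,J')$ depends only
on $e:=|J\cup J'|$. By double counting it equals $b\binom ze/\binom qe$. So
$BB^{\mathsf T}$ is a positive multiple of $B_0B_0^{\mathsf T}$. As
$t+1\le z\le q-t-1$, the rows of $B_0$ are linearly independent over $\mathbb R$
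\cite{Got}. Hence $b\ge\binom q{t+1}$, a contradiction.\uend

\medskip
An element $x$ of $Z\subseteq X$ is \emph{isolated in $Z$} if, for some short
$J$, no other element of $Z$ has the same trace on $W_J$.

\step{Claim 2.} Every nonempty $Z\subseteq X$ has an isolated element.

\step{Proof.} Fix a copy, a subset $J_0$ of it of size $t+1$, and $x_0\in Z$. Let
$Z_0$ consist of the elements of $Z$ that agree with $x_0$ on $W_{J_0}$. For
$x\in Z_0$, let $J(x)$ be the complement in the copy of the agreement set of
$(x,x_0)$. By Claim~1, $|J(x)|\le t$. Choose $x$ such that $J(x)$ is inclusionwise
maximal. Suppose that $y\in Z$ agrees with $x$ on $W_{J_0\cup J(x)}$. Then
$y\in Z_0$ and $J(y)\supseteq J(x)$, so $J(y)=J(x)$. On all other sets $W_i$ of
the copy, both $x$ and $y$ agree with $x_0$. So they agree on $A$, and
$y=x$.\uend

\step{Step 5: Rare traces.}
A \emph{fan} is a family $(Z_i)_{i\in P}$ in which each $Z_i$ is a set of tagged
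objects with distinct traces on $W_i$. Suppose that the objects in two fans are
given. To compare the pairs $(i,Z_i)$, we translate one index to the other and
make a recursive call with the group $\Gamma_i$ and the window $W_i$.
Lemma~\ref{lem:family} then compares the fans. This takes at most $4w^4$ calls,
all with windows of size at most $w/2$.

Call a trace on $W_i$ \emph{rare} if between $1$ and $\sqrt m/w$ elements of $X$
have it. These elements form its \emph{bundle}. For each $i$, take the set of all
bundles, tagged by their traces. This defines a fan that depends equivariantly on
$X$ and determines the union $X_{\mathrm{rare}}$ of all bundles. We do the same
for $X'$. We compare the bundles by at most $4w^4m^2$ recursive calls with window
$A$, and then we compare the two fans.

\step{Step 6: Frequent traces.}
We divide $X\setminus X_{\mathrm{rare}}$ into \emph{layers} by repeatedly removing
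all elements that are isolated in the current set. (This is recursive teaching in
the sense of \cite{ZLHZ}.) By Claim~2, the layers exhaust the set. Every element
is isolated in its own layer.

Let $Z$ be a layer, $J$ a short set, and $y$ a trace on $W_J$ that occurs in $Z$.
We define an object $o(J,y)$ with two entries. The first is the element of $Z$
with trace $y$ if this element is unique, and it is blank otherwise. The second is
a fan. If $i\notin J$ and $J\cup\{i\}$ is short, its $i$th set consists of the
objects $o(J\cup\{i\},y')$ for all traces $y'$ in $Z$ that extend $y$, each tagged
by the part of $y'$ on $W_i$. Otherwise its $i$th set is empty. None of these tags
is rare, so each set has at most $\min\{m,w\sqrt m\}$ elements.

The object for $J=\emptyset$ depends equivariantly on $Z$. It also determines $Z$,
because every element is isolated. So we can compare corresponding layers of $X$
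and $X'$ by comparing all their objects $o(J,y)$, in order of decreasing $|J|$.
Over all layers there are at most $w^{O(1)}m^5$ objects. Hence we make
$w^{O(1)}m^{10}$ recursive calls, each with at most $w\sqrt m$ objects and a window
of size at most $w/2$. The coset $\Iso_\Gamma(X,X')$ is the intersection of the
result of Step~5 with the results for all layers.

\step{Step 7: The running time.}
We regard restarts as part of the same call. There are only $w^{O(1)}$ of them,
because each shrinks $A$ or $\Gamma^A$. So a call takes time
$2^{O(c)}(m+|\Omega|)^{O(1)}$ apart from its recursive calls, and it remains to
count the calls. We show that a call with window $\{v\}$ leads to at most
$R_vm^{20}$ calls in total, where $\log R_v$ is at most a constant times the cost
of the subtree at $v$.

For a leaf, $R_v=1$. For an inner node $v$ with $b$ children, let $R$ be the
largest value $R_u$ of a child. If $v$ is wide, then by \eqref{eq:split} we may
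take $R_v=5b|\Gamma(v)|R$. If $v$ is narrow, let $R(w):=R\cdot2^{C\log^2w}$ for a
large constant $C$. Then
\begin{equation}\label{eq:gain}
R(w)\ge w^{C\log a}R(w/a)\qquad\text{for }2\le a\le w .
\end{equation}
We prove by induction on $m+w$ that a call whose window consists of $w$ children
of $v$ leads to at most $R(w)m^{20}$ calls. This is clear for $w=1$. For $w\ge2$,
the contributions, divided by $m^{20}$, are as follows.
\begin{itemize}
\item The smaller orbits in Step~3, over all restarts, and a final window of size
one contribute $O(w)R(w/2)$, by \eqref{eq:split}.
\item Case (a) in Step~3 contributes $a^{O(\log a)}wR(w/a)$.
\item The fans in Steps~5 and~6 contribute $w^{O(1)}R(w/2)$, because
$m^{10}(w\sqrt m)^{20}=w^{20}m^{20}$.
\item The bundles in Step~5 contribute at most $R(w)/2$, because
$4w^4m^2(\sqrt m/w)^{20}\le m^{20}/2$ for the current window size $w\ge8$.
\end{itemize}
By \eqref{eq:gain}, the first three contributions and the call itself amount to at
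most $R(w)/2$. So we may take $R_v=2R(b)$.
\end{proof}

\begin{theo}\label{theo:sets}
Let $\Gamma\le\Sym(\Omega)$ have orbits of size at most $s$. With an oracle for
String Isomorphism on $s^{O(1)}$ positions, two multisets of at most $m$ given
objects can be compared in time $s^{O(\log s)}(m+|\Omega|)^{O(1)}$.
\end{theo}

\begin{proof}
We sort the distinct objects by orbit and multiplicity, treat each sort
separately, and intersect the results. So let $X,X'$ be subsets of one orbit
$x^\Gamma$. By Lemmas~\ref{lem:wit} and~\ref{lem:string}, we compute a chain
\[
\Gamma=\Gamma_0>\Gamma_1>\dots>\Gamma_r=\Iso_\Gamma(x,x),
\]
in which $\Gamma_{i+1}$ is the stabiliser in $\Gamma_i$ of a string $z_i$ on a
$\Gamma_i$-tree of cost $O(\log^2s)$. Its length is at most $|\Omega|^2$.

For each $i$, the sets $x^{\Gamma_ig}$ form a block system of the orbit. An
\emph{$i$-piece} is a nonempty intersection of $X$ or $X'$ with such a block. The
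$r$-pieces are singletons, and the $0$-pieces are $X$ and $X'$. Suppose that all
$(i+1)$-pieces have been compared. To compare two $i$-pieces, we translate both
into $x^{\Gamma_i}$. Then every element that maps one to the other lies in
$\Gamma_i$. We view each of them as the set of its $(i+1)$-pieces, where the piece
in the block $x^{\Gamma_{i+1}g}$, for $g\in\Gamma_i$, has the tag $z_i^g$. These
tags are well defined, equivariant and distinct. So Lemma~\ref{lem:tag} applies.
We use it at most $4rm^2$ times.
\end{proof}

\section{Computing the Isomorphisms}\label{sec:iso}

\begin{lem}\label{lem:dp}
Given two vertex-coloured graphs with $n$ vertices, and the $s$-decompositions of
their underlying graphs from Theorem~\ref{theo:candec}, we can decide whether they
are isomorphic in time $s^{O(\log s)}n^{O(1)}$, with an oracle for String
Isomorphism on $s^{O(1)}$ positions.
\end{lem}

\begin{proof}
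For a node $t$, let $\Omega_t$ be the disjoint union of the sets $I_p$ over the
proper ancestors $p$ of $t$. We colour $I_p$ by the depth of $p$ and by $\chi_u$,
where $u$ is the child of $p$ on the path to $t$. For every vertex colour we add
one more element $i$ to $\Omega_t$, with a colour of its own. We let $A_i$ be the
class of that vertex colour and $B_i:=\emptyset$. All colour classes of $\Omega_t$
have size at most $s$.

The \emph{structure} of $t$ consists of the subgraph induced by $\gamma(t)$, the
coloured set $\Omega_t$, and the two relations $x\in A_i$ and $x\in B_i$ between
$\gamma(t)$ and $\Omega_t$. For nodes $t,t'$ of equal depth, in the same or in
different decompositions, let $\Lambda(t,t')$ be the set of bijections
$\Omega_t\to\Omega_{t'}$ that extend to isomorphisms between their structures. It
is a coset of a group with orbits of size at most $s$. The two graphs are
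isomorphic exactly if this coset is nonempty for the two roots. We compute all
$\Lambda(t,t')$ from the leaves upwards. This is immediate if $t$ or $t'$ is a
leaf.

Let $t,t'$ be inner nodes. All children $u$ of $t$ have the same set
$\Omega:=\Omega_t\cup I_t$, although its colouring depends on $u$. Define
$\Omega'$ for $t'$ in the same way. Call a bijection $\psi\colon\Omega\to\Omega'$
\emph{admissible} if there is a bijection $\pi$ from the children of $t$ to those
of $t'$ such that $\psi\in\Lambda(u,\pi(u))$ for all $u$.

\step{Claim 1.} $\Lambda(t,t')$ consists of the restrictions to $\Omega_t$ of the
admissible bijections.

\step{Proof.} The parts, rectangles and colourings at $t$ were constructed
canonically from the subgraph induced by $\gamma(t)$. So an isomorphism between the
structures of $t$ and $t'$ induces bijections between the children and between
$I_t$ and $I_{t'}$. These give an admissible bijection.

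Conversely, let $\psi$ be admissible. Extend it to an isomorphism for every child.
The union of the vertex maps preserves adjacency within the parts, and it is
compatible with membership in all sets $A_i,B_i$. By \ref{d2}, it also preserves
adjacency between the parts.\uend

\medskip
Fix a child $u_0$ of $t$ and try every child $u_0'$ of $t'$ as its image. If
$\Lambda(u_0,u_0')$ is nonempty, we use one of its elements to identify $\Omega'$
with $\Omega$. Let $\Gamma$ be the group of all permutations of $\Omega$ that
preserve the colouring belonging to $u_0$. Its orbits have size at most $s$, and
it contains every admissible bijection with $\pi(u_0)=u_0'$.

The structure of a child, taken up to isomorphisms that fix $\Omega$ pointwise, is
an object for $\Gamma$. We compare two such objects by intersecting
$\Lambda(u,u')$ with $\Gamma$. The admissible elements of $\Gamma$ are exactly
those that map the multiset of the objects of the children of $t$ to that of $t'$.
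We compute them by Theorem~\ref{theo:sets}, restrict them to $\Omega_t$, and take
the union over $u_0'$.
\end{proof}

\begin{theo}\label{theo:main}
There is a deterministic algorithm that, given $n$-vertex graphs $G$ and $G'$,
possibly vertex-coloured, computes the coset of all isomorphisms from $G$ to $G'$.
For every $k\ge2$, it runs in time
\begin{enumerate}
\item $k^{O(\log k)}n^{O(1)}$ if $G$ has clique width at most $k$, or more
generally has a $k$-hierarchy;
\item $2^{O(k^2)}n^{O(1)}$ if $G$ has rank width at most $k$.
\end{enumerate}
\end{theo}

\begin{proof}
We run the algorithm of Theorem~\ref{theo:candec} on $G$ with the parameters
$2,4,8,\dots$. We abort a run if a step is undefined or if the output is not an
$s$-decomposition for the promised $s$. Each run is canonical and takes polynomial
time. If $G$ has a $k$-hierarchy, then a run with parameter less than $2k$
succeeds. If the same run fails on $G'$, the graphs are not isomorphic. Otherwise
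Lemma~\ref{lem:dp} and Theorem~\ref{theo:si} decide isomorphism, under any vertex
colourings, in time $k^{O(\log k)}n^{O(1)}$. By individualising vertices,
polynomially many such decisions yield an isomorphism and generators for
$\Aut(G)$. This proves (1). Assertion (2) follows, because a graph of rank width
at most $k$ has a $2^k$-hierarchy.
\end{proof}

\begin{cor}\label{cor:tw}
Isomorphism of $n$-vertex graphs of tree width $k$, and of hypergraphs with $k$
vertices and $n$ edges, can be decided in time $k^{O(\log k)}n^{O(1)}$.
\end{cor}

\begin{proof}
In both cases we apply Theorem~\ref{theo:main} to the incidence graph, with its two
sides coloured. For a hypergraph, we obtain a $(k+1)$-hierarchy by adding first the
vertices and then the edges, one at a time.

For a graph, root a tree decomposition of width $k$, and assign every vertex and
every edge to the highest bag that contains it. At each bag, merge the branches of
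the children one at a time, then add the edges assigned to the bag, and then the
vertices. In a branch that is not a leaf, the original vertices have no neighbours
outside. Each edge has at most two, and they lie in the current bag. So we obtain a
$(k+2)^2$-hierarchy.
\end{proof}

\section{Conclusions}

The dependence of isomorphism testing on the clique width is at most
quasipolynomial, and it can be kept out of the exponent of $n$. The strongest
statement of this kind would be a polynomial time reduction from clique width $k$
to String Isomorphism on $k^{O(1)}$ positions. We have not proved this. Our
decomposition is computed in polynomial time, but Theorem~\ref{theo:sets} spends
time $s^{O(\log s)}$ outside its oracle, for instance when it enumerates a
quotient such as $\mathrm{GL}_r(2)$ with $s=2^r$. Any improvement of that theorem
carries over directly.

For rank width, we do not know whether $2^{O(k^2)}$ can be replaced by $2^{O(k)}$.
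The bipartite graph between the vectors and the linear forms of $\mathbb F_2^k$
has $2^{k+1}$ vertices and rank width at most $k$. So such a bound would decide in
time $2^{O(k)}$ whether two subsets of $\mathbb F_2^k$ are equivalent under
$\mathrm{GL}_k(2)$. As far as we know, this is open.

Finally, our algorithm compares two graphs and does not compute canonical forms.
The decomposition is canonical, so the missing ingredient is a canonisation
version of Theorem~\ref{theo:sets}.

\begin{thebibliography}{99}\small

\bibitem{ADS} S.~Arunachalam, A.~Dutt, and L.~Schatzki. Graph isomorphism in
parameterized quantum polynomial time. arXiv:2612.37693, 2026.

\bibitem{Bab} L.~Babai. Graph isomorphism in quasipolynomial time.
arXiv:1512.03547. Extended abstract in \emph{Proc.\ STOC}, 2016.

\bibitem{BabICM} L.~Babai. Groups, graphs, algorithms: the graph isomorphism
problem. In \emph{Proc.\ ICM}, 2018.

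\bibitem{CP} G.~Chen and I.~Ponomarenko. \emph{Lectures on Coherent
Configurations}. 2019.

\bibitem{CO} B.~Courcelle and S.~Olariu. Upper bounds to the clique width of
graphs. \emph{Discrete Appl.\ Math.}, 101:77--114, 2000.

\bibitem{DM} M.~DeVos and B.~Mohar. Small separations in vertex transitive graphs.
\emph{Electron.\ Notes Discrete Math.}, 24, 2006.

\bibitem{DixM} J.D. Dixon and B.~Mortimer. \emph{Permutation Groups}. Springer,
1996.

\bibitem{Got} D.H. Gottlieb. A certain class of incidence matrices. \emph{Proc.\
Amer.\ Math.\ Soc.}, 17:1233--1237, 1966.

\bibitem{GN} M.~Grohe and D.~Neuen. Canonisation and definability for graphs of
bounded rank width. arXiv:1901.10330, 2019.

\bibitem{GNSW} M.~Grohe, D.~Neuen, P.~Schweitzer, and D.~Wiebking. An improved
isomorphism test for bounded-tree-width graphs. arXiv:1803.06858, 2018.

\bibitem{GNW} M.~Grohe, D.~Neuen, and D.~Wiebking. Isomorphism testing for graphs
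excluding small minors. arXiv:2004.07671, 2020.

\bibitem{GS} M.~Grohe and P.~Schweitzer. Isomorphism testing for graphs of bounded
rank width. In \emph{Proc.\ FOCS}, 2015. arXiv:1505.03737.

\bibitem{HJ1} M.~Hajiaghayi and M.~JafariRaviz. Deterministic $n^{O(\log n)}$
graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399, 2026.

\bibitem{HJ2} M.~Hajiaghayi and M.~JafariRaviz. Deterministic graph isomorphism in
$n^{o(\log n)}$ time. arXiv:2612.39483, 2026.

\bibitem{Kal} A.~Kalampakas. Decomposition profiles and Weisfeiler-Leman dimension
for graphs of bounded rank width. arXiv:2610.10800, 2026.

\bibitem{KL} W.M. Kantor and E.M. Luks. Computing in quotient groups. In
\emph{Proc.\ STOC}, pages 524--534, 1990.

\bibitem{LPPS} D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh.
Fixed-parameter tractable canonization and isomorphism test for graphs of bounded
treewidth. In \emph{Proc.\ FOCS}, pages 186--195, 2014.

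\bibitem{Lov} L.~Lov\'asz. Submodular functions and convexity. In
\emph{Mathematical Programming: The State of the Art}, pages 235--257. Springer,
1983.

\bibitem{Luk} E.M. Luks. Isomorphism of graphs of bounded valence can be tested in
polynomial time. \emph{J.\ Comput.\ System Sci.}, 25:42--65, 1982.

\bibitem{Luk87} E.M. Luks. Computing the composition factors of a permutation
group in polynomial time. \emph{Combinatorica}, 7:87--99, 1987.

\bibitem{Mil} G.L. Miller. Isomorphism of graphs which are pairwise $k$-separable.
\emph{Information and Control}, 56:21--33, 1983.

\bibitem{Neu} D.~Neuen. Hypergraph isomorphism for groups with restricted
composition factors. \emph{ACM Trans.\ Algorithms}, 18(3), 2022.

\bibitem{OS} S.~Oum and P.D. Seymour. Approximating clique-width and branch-width.
\emph{J.\ Combin.\ Theory Ser.\ B}, 96:514--528, 2006.

\bibitem{Rao} M.~Rao. Clique-width of graphs defined by one-vertex extensions.
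\emph{Discrete Math.}, 308:6157--6165, 2008.

\bibitem{RW} D.K. Ray-Chaudhuri and R.M. Wilson. On $t$-designs. \emph{Osaka J.\
Math.}, 12:737--744, 1975.

\bibitem{Sch} A.~Schrijver. A combinatorial algorithm minimizing submodular
functions in strongly polynomial time. \emph{J.\ Combin.\ Theory Ser.\ B},
80:346--355, 2000.

\bibitem{SW} P.~Schweitzer and D.~Wiebking. A unifying method for the design of
algorithms canonizing combinatorial objects. In \emph{Proc.\ STOC}, 2019.
arXiv:1806.07466.

\bibitem{Sco} L.L. Scott. Representations in characteristic $p$. In \emph{The
Santa Cruz Conference on Finite Groups}, pages 319--331. AMS, 1980.

\bibitem{Ser} \'A.~Seress. \emph{Permutation Group Algorithms}. Cambridge
University Press, 2003.

\bibitem{Top} D.M. Topkis. Minimizing a submodular function on a lattice.
\emph{Operations Research}, 26:305--321, 1978.

\bibitem{Wie} D.~Wiebking. Graph isomorphism in quasipolynomial time parameterized
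by treewidth. In \emph{Proc.\ ICALP}, 2020.

\bibitem{YCL} Ye, Chu, and Lin. Preprint on fixed-parameter isomorphism testing
for graphs of bounded degree, 2026. Cited after \cite{ADS,HJ2}.

\bibitem{ZLHZ} S.~Zilles, S.~Lange, R.~Holte, and M.~Zinkevich. Models of
cooperative teaching and learning. \emph{J.\ Mach.\ Learn.\ Res.}, 12:349--384,
2011.

\end{thebibliography}
\end{document}
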